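\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\divg}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Infinitely many higher critical points]{Infinitely many higher critical points in the Bernoulli free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Alt--Caffarelli functional in a bounded domain of $\R^N$, $N\ge3$, with disconnected boundary. For an open dense set of positive boundary values and every large value of the Bernoulli constant, we find infinitely many critical points with analytic free boundary. Their energies are bounded, while their Morse indices and the numbers of components of their free boundaries tend to infinity. No symmetry is assumed. We also show that the modulus of any harmonic function whose gradient is small on its nodal set is locally a limit of classical solutions, even when the nodal set is singular.
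\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the functional of Alt and Caffarelli \cite{AC},
\[
J(u)=\int_\Omega\left[|\nabla u|^2+\lambda^2\chi_{\set{u>0}}\right]dx ,
\]
where $\Omega$ is a smooth bounded domain in $\R^N$, $N\ge3$, $\lambda>0$, and $u$ has prescribed boundary values $u_0>0$. Its Euler--Lagrange equation is Bernoulli's problem
\begin{equation}\label{eq:B}
\Delta u=0\ \text{ in }\set{u>0},\qquad |\nabla u|=\lambda\ \text{ on }F(u),\qquad u=u_0\ \text{ on }\partial\Omega,
\end{equation}
in which $F(u)=\Omega\cap\partial\set{u>0}$ is the free boundary. The case $u_0\equiv1$ is known as the interior Bernoulli problem. We ask how many critical points $J$ can have for fixed data, and how large their Morse index can be.

Our first result, Theorem \ref{thm:main}, produces infinitely many classical solutions of \eqref{eq:B} near the modulus of a harmonic function that changes sign. The second, Theorem \ref{thm:generic}, deduces that infinite multiplicity is the generic situation when $\partial\Omega$ is disconnected and $\lambda$ is large. The third, Theorem \ref{thm:local}, shows that limits of classical solutions can have the singularities of an arbitrary harmonic nodal set.

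Minimizers and stable solutions are now well understood; see the survey \cite{FR}. Much less is known about the existence of unstable solutions. Jerison and Perera \cite{JP} began the variational study of higher critical points by constructing a mountain pass solution for a two-phase version of $J$ with a superlinear term, and Perera \cite{P} obtained two solutions of a related problem. Unstable, or hyperbolic, solutions of the interior Bernoulli problem are studied in \cite{FlR,HO}. Symmetric or periodic solutions in the whole space are constructed in \cite{BSS,T,LWW,HKM,BK}. To our knowledge, no earlier result gives infinitely many solutions in a bounded domain without symmetry.

Kriventsov and Weiss \cite{KW} described the possible limits of classical solutions. Their class of variational solutions contains $|v|$ for every harmonic function $v$, and the main difficulty in their work comes from degenerate points, such as the origin for $|x_1x_2|$. They observed that the functions $\alpha|x_N|$, $0<\alpha<\lambda$, are limits of the periodic solutions of \cite{BSS}, and proved that slopes larger than $\lambda$ do not occur. Theorem \ref{thm:local} is a partial converse to their compactness theorem. In particular, $|x_1x_2|$ is a limit of classical solutions near the origin, although in dimension three it is not a limit of stable ones \cite{CFFS}.

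Our results have three limitations. They concern $J$, and not the plasma functional of \cite{JP}. They do not cover $N=2$, where the logarithm changes the comparison arguments of Section \ref{sec:maxmin}. Finally, the constant $a$ below is small, whereas we expect the theorems to hold for every $a<1$.

We now give precise statements. The second variation in the following definition is the one computed in \cite{CJK}.

\begin{definition}
A \emph{classical solution} of \eqref{eq:B} is a continuous function $u\ge0$ on $\bar\Omega$ such that $\set{u=0}$ is the closure of a smooth open set compactly contained in $\Omega$, $u$ is smooth up to $F(u)$ from the positive side, and \eqref{eq:B} holds pointwise. Its \emph{Morse index} is the index of the form
\begin{equation}\label{eq:index}
\phi\mapsto\int_{\set{u>0}}|\nabla\phi|^2\,dx-\int_{F(u)}H_F\,\phi^2\,dS,\qquad\phi\in C_0^\infty(\Omega).
\end{equation}
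Here $dS$ is surface measure and $H_F$ is the sum of the principal curvatures of $F(u)$, positive where $\set{u=0}$ is strictly convex.
\end{definition}

\begin{theorem}\label{thm:main}
For each $N\ge3$ there is a constant $a=a(N)>0$ with the following property. Let $v\in C^\infty(\bar\Omega)$ be harmonic and nowhere zero on $\partial\Omega$. Suppose that $\Sigma=\set{v=0}$ is nonempty and
\[
0<|\nabla v|\le a\lambda\quad\text{on }\Sigma .
\]
Then for every small $\eps>0$, problem \eqref{eq:B} with $u_0=|v|$ has a classical solution $u_\eps$ such that

a) The set $\set{u_\eps=0}$ consists of $k_\eps$ disjoint strictly convex bodies with analytic boundaries and diameters comparable to $\eps$, and $k_\eps$ is comparable to $\eps^{1-N}$.

b) The Morse index of $u_\eps$ is at least $k_\eps$.

c) As $\eps\to0$, $u_\eps\to|v|$ uniformly and in $H^1(\Omega)$, $F(u_\eps)\to\Sigma$ in Hausdorff distance, and $\lambda\,dS|_{F(u_\eps)}\to2|\nabla v|\,dS|_\Sigma$ weakly.
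\end{theorem}

\begin{theorem}\label{thm:generic}
Suppose that $\partial\Omega$ is disconnected. For an open dense set of positive functions $u_0\in C^\infty(\partial\Omega)$ and every $\lambda\ge\lambda_0(\Omega,u_0)$, problem \eqref{eq:B} has infinitely many classical solutions, with bounded energy and unbounded Morse index. The same holds for $u_0\equiv1$ on an open dense set of smooth domains with disconnected boundary. This set contains every ring between two smooth domains that are star-shaped about a common point.
\end{theorem}

\begin{theorem}\label{thm:local}
Let $v$ be harmonic near $\bar B_1\subset\R^N$, $N\ge3$, with $|\nabla v|<a\lambda$ on $\set{v=0}\cap\bar B_1$. Then $|v|$ is the uniform limit on $\bar B_1$ of classical solutions defined in neighborhoods of $\bar B_1$.
\end{theorem}

The solutions are obtained by opening many small, nearly round holes along $\Sigma$. This is analogous to the doubling of a minimal surface \cite{KM}, a method applied to symmetric one-phase cones in \cite{HKM}. The idea of placing the necks of a doubling at an extremum of a Coulomb energy is due to Chu and Stern \cite{CS}, and that of using the number of bumps as the large parameter in a fixed problem to Wei and Yan \cite{WY}. Two features distinguish the present situation. The ratio of the size of the holes to their spacing does not tend to zero, so their distortion is not negligible. Also, the holes can move off $\Sigma$, and the solution is a maximum in the tangential directions but a minimum in the normal ones. We therefore use a max-min procedure, which needs no nondegeneracy of the maximum.

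The proof is organized as follows. Section \ref{sec:one} treats one hole in a given harmonic field. In Section \ref{sec:red} we define a function $W$ of the positions and charges of the holes whose critical points are exact solutions. In Section \ref{sec:convex} we show that $W$ is convex in the heights of the holes above $\Sigma$. In Section \ref{sec:maxmin} we minimize over the heights, subject to constraints, and maximize over everything else, including the number of holes. Inserting or removing one hole gives pointwise estimates, as in Frostman's theorem in potential theory. In Section \ref{sec:heights} we show that the constraints on the heights are inactive, by a two-point maximum principle in the spirit of \cite{S,KNV}. The theorems are proved in Section \ref{sec:proofs}. The appendix, Section \ref{sec:app}, contains a second variation inequality used in Section \ref{sec:convex}.

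\section{One hole in a harmonic field}\label{sec:one}

In this section $\lambda=1$. Let $\omega$ be the area of the unit sphere, and put
\[
\Gamma(x)=\frac{|x|^{2-N}}{N-2},\qquad b_1=\frac1{N-2},
\]
so that $-\Delta\Gamma=\omega\delta_0$. We also write $\Gamma(r)$ for the value at radius $r$. The function $(b_1-\Gamma)_+$ solves the free boundary problem, and its zero set is $\bar B_1$.

Let $\G$ be the Hilbert space of harmonic $g\in L^2(B_4)$ with $g(0)=0$ and $\nabla g(0)=0$. For harmonic $f$ let $\Pi f=f-f(0)-\nabla f(0)\cdot x$. For small $\varphi\in C^{2,1/2}(\partial B_1)$, let $K$ be the body bounded by the radial graph $r=1+\varphi$, with outer normal $\nu$. If $f$ is harmonic in $B_4$, let $\sigma$ be the measure on $\partial K$ with $\Gamma*\sigma=f$ on $K$. Put
\[
U=f-\Gamma*\sigma,\qquad e(K,f)=\int f\,d\sigma-|K|/\omega .
\]
Then $U=0$ on $K$ and $\omega\,d\sigma=\partial_\nu U\,dS$. The number $\omega\int f\,d\sigma$ is the least Dirichlet integral in $\R^N$ of a function that equals $f$ on $K$ and vanishes at infinity. Hadamard's formula therefore gives, if $\partial K$ moves with normal velocity $\theta$,
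\begin{equation}\label{eq:had}
\dot e=2\int\dot f\,d\sigma+\frac1\omega\int_{\partial K}(|\nabla U|^2-1)\,\theta\,dS .
\end{equation}

\begin{lemma}\label{lem:one}
There are $\delta=\delta(N)\in(0,1/2)$ and a smooth map $(q,g)\mapsto(\varphi,b,E)$, defined with bounded first and second derivatives near $\set{|q-1|\le\delta,\ \|g\|\le\delta}\subset\R\times\G$, such that the following hold with $f=b+E\cdot x+g$.

a) $\partial_\nu U=1$ on $\partial K$, $\int d\sigma=q$, $\int x\,d\sigma=0$, and $\int\nabla f\,d\sigma=0$.

b) The function $S(q,g)=e(K,f)-2qb$ satisfies $\partial_qS=-2b$ and $D_gS=2p(q,g)$, where $p(q,g)\in\G^*$ is integration against $\sigma$.

c) The construction commutes with orthogonal transformations. Moreover, $p(q,0)=0$ and $S(q,0)=-\frac{2(N-1)}{N(N-2)}\,q^{N/(N-1)}$.

d) $K\subset B_{3/2}$ is strictly convex, and the form \eqref{eq:index} for $U$ is negative on some $\phi\in C_0^\infty(B_4)$.
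\end{lemma}

\begin{proof}
We solve the first three equations in (a) for $(\varphi,b,E)$ near $(0,b_1,0)$. By Schauder theory, $\partial_\nu U$, pulled back to the sphere, is a smooth function of $(\varphi,f)$ with values in $C^{1,1/2}$. To linearize, let $f$ vary by $\alpha r^nY_n$ and $\varphi$ by $\tau Y_n$, where $Y_n$ is a spherical harmonic of degree $n$. Since $U=0$ on $\partial K$, $U$ varies by $(\alpha r^n-(\alpha+\tau)r^{2-N-n})Y_n$. Hence $\partial_\nu U$ varies by
\[
\big[(2n+N-2)\alpha+(n-1)\tau\big]Y_n .
\]
For $n=0$ and $n=1$, respectively, $\int d\sigma$ and $\int x\,d\sigma$ vary by nonzero multiples of $\alpha+\tau$. In these two modes $\alpha$ is an unknown, and the resulting $2\times2$ systems are invertible. For $n\ge2$ we have $\alpha=0$. On these modes the linearization is the exterior Dirichlet-to-Neumann map minus $N-1$, with eigenvalues $n-1$, and it is an isomorphism from $C^{2,1/2}$ to $C^{1,1/2}$. Thus the implicit function theorem applies.

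By \eqref{eq:had}, the three equations say that $e(K,f)-2qb$ is stationary in $(\varphi,b,E)$. This gives (b). Translating $K$ is equivalent to translating $f$, so \eqref{eq:had} also gives $\int\nabla f\,d\sigma=0$. Part (c) follows from local uniqueness and the radial solution, for which $K$ has radius $q^{1/(N-1)}$ and $b=b_1q^{1/(N-1)}$.

For $K=\bar B_1$ and $\phi=(|x|^{2-N}-3^{2-N})_+$, the form \eqref{eq:index} equals
\[
\omega(1-3^{2-N})\big[(N-2)-(N-1)(1-3^{2-N})\big],
\]
which is negative because $3^{N-2}>N-1$. Part (d) follows by smoothing $\phi$ and decreasing $\delta$.
\end{proof}

We will use the strictly convex function
\[
\gamma(q)=\frac2{N(N-2)}-2b_1q-S(q,0),
\]
which satisfies $\gamma(1)=\gamma'(1)=0$.

\section{The reduced functional}\label{sec:red}

Let $v$ be as in Theorem \ref{thm:main}. Dividing $v$ by $\lambda$, we may take $\lambda=1$. We rescale so that the holes have unit size. Denote the original data by $\Omega_1,v_1,\Sigma_1$, and put
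\[
L=1/\eps,\qquad\Omega=L\Omega_1,\qquad v=Lv_1(\cdot/L),\qquad\Sigma=L\Sigma_1 .
\]
Let $h$ be the harmonic function with boundary values $|v|$, and let $G(x,y)=\Gamma(x-y)-H(x,y)$ be the Green function of $\Omega$. Fix $c_0>0$ so small that $\Sigma$ is nearly flat at the scale $c_0L$ and that, within distance $10c_0L$ of $\Sigma$, we have $|\nabla v|\ge c$ and
\begin{equation}\label{eq:reg}
|D^kv|+|D^kh|\le C_kL^{1-k},\qquad|D^kH|\le C_kL^{2-N-k}.
\end{equation}

The parameters are chosen in the following order: large numbers $D\ge20$ and $\ell\ge2D$, and then a small $a$, all depending only on $N$; an exponent $\beta\in(0,1/4]$ depending on $\Omega_1$ and $v_1$; and finally a large $L$. Constants $C_N,c_N$ depend only on $N$, and not on $D,\ell,a$. Constants $C,c$ may depend on everything except $\beta$ and $L$, and $C_\beta$ may also depend on $\beta$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform in all other variables.

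Put
\[
T=(\log L)^{4/\beta},\qquad m(d)=T^{1+\beta/3}(d/L)^\beta .
\]
Let $Z$ be the convex compact set of \emph{height functions} $\zeta:\Sigma\to[-T,T]$ with $|\zeta(y)-\zeta(y')|\le m(|y-y'|)$. Let $X(y,z)$ be the flow of $n=\nabla v/|\nabla v|^2$ starting from $y\in\Sigma$, so that $v(X(y,z))=z$.

A \emph{configuration} is a finite set $Y=\set{y_i}\subset\Sigma$ with $d_{ij}:=|y_i-y_j|\ge D$ for $i\ne j$, together with charges $q_i\in[1-\delta,1+\delta]$. Given also $\zeta\in Z$, we put
\[
z_i=\zeta(y_i),\qquad x_i=X(y_i,z_i),\qquad r_{ij}=|x_i-x_j| .
\]
Then
\begin{equation}\label{eq:dist}
|(x_i-x_j)-(y_i-y_j)|\le C\big(m(d_{ij})+Td_{ij}/L\big)=o(1)\,d_{ij}.
\end{equation}
Since $m$ is subadditive, McShane's extension shows that the vectors $z=(z_i)$ fill the polytope
\[
Z(Y)=\set{z:\ |z_i|\le T,\ \ z_i-z_j\le m(d_{ij})\text{ for }i\ne j}.
\]
A ball of radius $\rho\in[1,c_0L]$ contains at most $C_N\rho^{N-1}$ points of $Y$, and $\#Y\le CL^{N-1}$. Hence, summing over $j\ne i$,
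\begin{equation}\label{eq:sums}
\begin{gathered}
\sum_{d_{ij}\ge\rho}d_{ij}^{-N}\le\frac{C_N}\rho+\frac CL,\qquad\sum_{d_{ij}\le\rho}d_{ij}^{2-N}\le C\rho,\\
\sum d_{ij}^{1-N}\le C\log L,\qquad\sum\big(m(d_{ij})+m(d_{ij})^2\big)d_{ij}^{-N}=o(1).
\end{gathered}
\end{equation}
We use these and similar bounds without further comment.

The potential of the point charges, and its regular part at $x_i$, are
\[
\psi=h-\sum_jq_jG(\cdot,x_j),\qquad\psi_i=\psi+q_i\Gamma(\cdot-x_i).
\]
To account for the shapes of the holes, we attach to $x_i$ an element $p_i\in\G^*$ and the functional
\[
\ip{\sigma_i}{f}=q_if(x_i)+\ip{p_i}{\Pi f(x_i+\cdot)}
\]
on harmonic functions. Since $\|\Pi f\|\le C_N\sup_{B_4}|D^2f|$, the term $p_i$ behaves like a second derivative in all estimates. The field acting on the $i$th hole is
\[
\Phi_i(x)=h(x)-\sum_{j\ne i}\ip{\sigma_j}{\Gamma(x-\cdot)}+\sum_j\ip{\sigma_j}{H(x,\cdot)} .
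\]
We have $\Pi\Phi_i(x_i+\cdot)=g_i^0-\sum_jA_{ij}p_j$, where $g_i^0=\Pi\psi_i(x_i+\cdot)$, $A$ is symmetric, and
\[
\|g_i^0\|\le C_N\sum_{j\ne i}d_{ij}^{-N}+\frac CL,\qquad\|A_{ij}\|\le C_Nd_{ij}^{-N-2}+CL^{-N-2}.
\]
(The first term is absent for $i=j$.) Thus $\|g_i^0\|$ and the norms of $A$ on $\ell^\infty$ and $\ell^2$ are at most $C_N/D$ for large $L$. If $D$ is large, the contraction principle gives a unique solution of
\begin{equation}\label{eq:fix}
g=g^0-Ap,\qquad p_i=p(q_i,g_i),\qquad\|g_i\|\le\delta .
\end{equation}
It depends smoothly on $(x,q)$ in an open set containing all the positions and charges above, and $\|p_i\|\le C_N$.

The \emph{reduced functional} is $W=W_0+R$, where
\begin{align*}
W_0&=\sum_i\big[2q_i(h(x_i)-b_1)-\gamma(q_i)\big]-\sum_{i\ne j}q_iq_j\Gamma(x_i-x_j)+\sum_{i,j}q_iq_jH(x_i,x_j),\\
R&=2\ip p{g^0}-\ip p{Ap}+\sum_i\big[S(q_i,g_i)-S(q_i,0)-2\ip{p_i}{g_i}\big].
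\end{align*}
Equations \eqref{eq:fix} say that the expression for $R$ is stationary in $(p,g)$. Therefore first derivatives of $R$ may be computed with $p$ and $g$ frozen.

\begin{lemma}\label{lem:crit}
If $\nabla_{x,q}W=0$, then \eqref{eq:B} has a classical solution with boundary values $|v|$ whose zero set is $\bigcup_i(x_i+K_i)$, where $K_i$ is the body of Lemma \ref{lem:one} for $(q_i,g_i)$.
\end{lemma}

\begin{proof}
Up to a function of $q$, the expression $W_0+2\ip p{g^0}-\ip p{Ap}$ equals
\[
2\sum_i\ip{\sigma_i}h-\sum_{i\ne j}\ip{\sigma_i\otimes\sigma_j}\Gamma+\sum_{i,j}\ip{\sigma_i\otimes\sigma_j}H .
\]
Hence, by Lemma \ref{lem:one} (b),
\[
\partial_{q_i}W=2\Phi_i(x_i)-2b(q_i,g_i),\qquad\nabla_{x_i}W=2\ip{\sigma_i}{\nabla\Phi_i}.
\]
Let $f_i$ and the measure on $\partial K_i$ be those of Lemma \ref{lem:one}, translated to $x_i$. By part (a) of that lemma, this measure acts on harmonic functions as $\sigma_i$ does, so we denote it by $\sigma_i$ as well. By \eqref{eq:fix}, $\Phi_i-f_i$ is affine. It vanishes at $x_i$ because $\partial_{q_i}W=0$. Its gradient vanishes because $\ip{\sigma_i}{\nabla\Phi_i}=0=\ip{\sigma_i}{\nabla f_i}$. Thus $\Phi_i=f_i$, and
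\begin{equation}\label{eq:u}
u=h-\sum_j\int G(\cdot,y)\,d\sigma_j(y)
\end{equation}
equals $f_i-\Gamma*\sigma_i$ in $B_4(x_i)$. So $u$ vanishes on the holes and has slope $1$ on their boundaries. It is harmonic elsewhere, and positive there by the maximum principle. The free boundary is $C^{2,1/2}$, hence analytic \cite{KN}.
\end{proof}

We next estimate the effect of inserting one hole. For $y\in\Sigma$ put $s(y)=\sum_{y_j\ne y}|y-y_j|^{-N}$.

\begin{lemma}\label{lem:insert}
Let $Y'$ be a configuration obtained from $Y$ by adding a point $y$ with charge $q_0$. Let $\zeta\in Z$ and $x=X(y,\zeta(y))$, and let $\psi$ be the potential of $(Y,\zeta)$. Then
\[
\big|W(Y',\zeta)-W(Y,\zeta)-2q_0(\psi(x)-b_1)+\gamma(q_0)\big|\le C_Ns(y)+C/L .
\]
\end{lemma}

\begin{proof}
For $W_0$ the error is $q_0^2H(x,x)=O(1/L)$. For $R$, give the new hole the index $0$. Multiply by $\tau\in[0,1]$ the vector $g_0^0$, the contribution of $q_0$ to the other $g_j^0$, and all blocks of $A$ with an index $0$. System \eqref{eq:fix} remains solvable. At $\tau=0$ we have $g_0=p_0=0$, and the stationary value is $R(Y,\zeta)$. By stationarity, its derivative in $\tau$ is bounded by $C_Ns(y)+C/L$.
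\end{proof}

Finally, consider a change of heights. Let two points $x_i,x_j$ move with constant speeds $\dot z_i=\xi_i$ and $\dot z_j=\xi_j$, and put $r=x_i-x_j$, $d=d_{ij}$. Taylor's formula gives $\nabla v(x_i)\cdot r=z_i-z_j+O(d^2/L)$. Since $|D^kn|\le CL^{-k}$,
\begin{equation}\label{eq:kin}
\begin{aligned}
|\dot r-(\xi_i-\xi_j)n(x_i)|&\le C|\xi_j|\,d/L,\\
|r\cdot\dot r|&\le C(m(d)+d^2/L)\,|\xi_i-\xi_j|+C|\xi_j|\,d^2/L,\\
|\ddot r|&\le C|\xi_i-\xi_j|(|\xi_i|+|\xi_j|)/L+C\xi_j^2\,d/L^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:vary}
In Lemma \ref{lem:insert}, replacing $\zeta$ by $\zeta'\in Z$ changes $\psi(x)$ by at most $C\|\zeta'-\zeta\|_\infty+o(1)$.
\end{lemma}

\begin{proof}
Move along the segment from $\zeta$ to $\zeta'$, and put $t=\|\zeta'-\zeta\|_\infty$. The terms involving $h$ and $H$ change by $O(t)$, by \eqref{eq:reg}. The derivative of $\Gamma(r)$ is $-|r|^{-N}r\cdot\dot r$, and the difference of the speeds is at most $2\min(m(d),t)$. By \eqref{eq:kin}, this derivative is bounded by $Cm(d)^2d^{-N}+Ct\,d^{2-N}/L$. Now sum using \eqref{eq:sums}.
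\end{proof}

\section{Convexity in the heights}\label{sec:convex}

On $\Sigma_1$ define
\[
\mu=\frac2\omega|\nabla v_1|\,dS,\qquad\mu_L=L^{1-N}\sum_iq_i\delta_{y_i/L}.
\]
For $\xi\in C^\infty(\Sigma_1)$, put $y_\tau=X(y,\tau\xi(y))$ and
\begin{equation}\label{eq:Q}
\mathcal E(\tau)=2\int h(y_\tau)\,d\mu(y)-\iint G(y_\tau,y'_\tau)\,d\mu(y)\,d\mu(y'),\qquad Q(\xi)=\mathcal E''(0),
\end{equation}
where $X,h,G$ are those of $\Omega_1$. We may differentiate under the integral sign. The term coming from $\Gamma$ in the integrand of $Q$ is bounded by
\[
C(\xi(y)-\xi(y'))^2|y-y'|^{-N}+C(\xi(y)^2+\xi(y')^2)|y-y'|^{2-N}.
\]
Hence $Q$ extends continuously to $H^{1/2}(\Sigma_1)$. Let $Q_\eta$ be the form obtained by omitting this term where $|y-y'|\le\eta$. It is continuous on $L^2$, and $Q_\eta(\xi)\to Q(\xi)$ as $\eta\to0$ for each $\xi\in H^{1/2}$. We show in the appendix that $Q(\xi)>0$ for $\xi\ne0$.

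\begin{proposition}\label{prop:convex}
Suppose that a configuration is given for each large $L$, and that $\mu_L\to\mu$ weakly. Then there is $c_1>0$ such that, for large $L$,
\[
D_z^2W[\xi,\xi]\ge c_1L^{-1}\|\xi\|^2\qquad\text{for all }z\in Z(Y),\ \xi\in\R^Y,
\]
where $\|\xi\|^2=\sum\xi_i^2$.
\end{proposition}

\begin{proof}
Dots denote derivatives along $\dot z=\xi$. Put $V_{ij}=|\dot x_i-\dot x_j|$. Since $|n|\ge1$, \eqref{eq:kin} gives
\begin{equation}\label{eq:xiV}
(\xi_i-\xi_j)^2\le2V_{ij}^2+C\xi_j^2d_{ij}^2/L^2 .
\end{equation}

We first estimate $\ddot R$. Let $B=\dot g^0-\dot Ap$. By stationarity $\dot R=2\ip p{\dot g^0}-\ip p{\dot Ap}$, so
\[
\ddot R=2\ip p{\ddot g^0}-\ip p{\ddot Ap}+2\ip{\dot p}B .
\]
Differentiating \eqref{eq:fix} gives $\|\dot p\|_{\ell^2}\le C_N\|B\|_{\ell^2}$. The terms involving $\Gamma$ depend only on the differences $x_i-x_j$, and the others are controlled by \eqref{eq:reg}. Thus
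\[
\|B_i\|\le C_N\sum_{j\ne i}V_{ij}d_{ij}^{-N-1}+CL^{-2}|\xi_i|+CL^{-N-1}\sum_j|\xi_j| .
\]
Estimating the first two terms of $\ddot R$ in the same way and using the Cauchy--Schwarz inequality, we obtain
\[
|\ddot R|\le C_N\sum_{i\ne j}\big(V_{ij}^2+|\ddot x_i-\ddot x_j|\big)d_{ij}^{-N-1}+CL^{-2}\|\xi\|^2 .
\]
In the last line of \eqref{eq:kin}, use $|\xi_i-\xi_j||\xi_i|/L\le L^{-1/2}(\xi_i-\xi_j)^2+L^{-3/2}\xi_i^2$, and likewise for $\xi_j$. With \eqref{eq:xiV}, this gives
\begin{equation}\label{eq:Rdd}
|\ddot R|\le C_N\sum_{i\ne j}V_{ij}^2d_{ij}^{-N-1}+o(1)L^{-1}\|\xi\|^2 .
\end{equation}

Next, for $r=x_i-x_j$,
\[
-\frac{d^2}{d\tau^2}\Gamma(r)=|r|^{-N}\big(|\dot r|^2+r\cdot\ddot r\big)-N|r|^{-N-2}(r\cdot\dot r)^2 .
\]
By \eqref{eq:kin} and \eqref{eq:xiV}, there is $\eta_0>0$ such that, for $d_{ij}\le\eta_0L$ and large $L$, this is at least
\[
\tfrac12V_{ij}^2d_{ij}^{-N}-C(\xi_i^2+\xi_j^2)d_{ij}^{2-N}L^{-2}.
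\]
Fix $\eta\le\eta_0$, and let $W_\eta$ be $W_0$ without the terms $\Gamma(x_i-x_j)$ for which $d_{ij}\le\eta L$. If $D$ is large, these pairs absorb their own contribution to \eqref{eq:Rdd}. The other pairs contribute $o(1)L^{-1}\|\xi\|^2$ to \eqref{eq:Rdd}. Therefore
\begin{equation}\label{eq:garding}
\ddot W\ge c\sum_{0<d_{ij}\le\eta L}(\xi_i-\xi_j)^2d_{ij}^{-N}+\ddot W_\eta-(C\eta+o(1))L^{-1}\|\xi\|^2 .
\end{equation}

Suppose the proposition fails. Then, along a sequence, $\sum q_i\xi_i^2=L^{N-1}$ and $\limsup L^{2-N}\ddot W\le0$. Regard $\xi$ as a function in $L^2(\mu_L)$ of norm one. Since $|\ddot W_{\eta_0}|\le CL^{N-2}$, inequality \eqref{eq:garding} gives
\begin{equation}\label{eq:half}
\iint_{0<|y-y'|\le\eta_0}\frac{(\xi(y)-\xi(y'))^2}{|y-y'|^N}\,d\mu_L\,d\mu_L\le C .
\end{equation}
Partition $\Sigma_1$ into cells of diameter at most $\rho$, with $\mu$-measure at least $c\rho^{N-1}$ and with null boundaries. Let $\bar\xi$ be the average of $\xi$ on each cell. By \eqref{eq:half}, $\int(\xi-\bar\xi)^2d\mu_L\le C\rho$ for large $L$. Since $\rho$ is arbitrary, along a subsequence
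\[
\xi\mu_L\to\xi_\infty\mu,\qquad\xi^2\mu_L\to\xi_\infty^2\mu
\]
weakly, for some $\xi_\infty$ with $\int\xi_\infty^2d\mu=1$. Passing to the limit in \eqref{eq:half} away from the diagonal shows that $\xi_\infty\in H^{1/2}$. Also $L^{2-N}\ddot W_\eta\to Q_\eta(\xi_\infty)$, because $T/L\to0$. Now \eqref{eq:garding} gives $Q_\eta(\xi_\infty)\le C\eta$. Letting $\eta\to0$, we contradict Lemma \ref{lem:Q}.
\end{proof}

\section{Max-min configurations}\label{sec:maxmin}

Define
\[
\widehat W(Y,q)=\min_{\zeta\in Z}W(Y,q,\zeta).
\]
If $z\in Z(Y)$ and $0<\tau<1$, then $\tau z\in Z(Y')$ for all $Y'$ near $Y$. So $\widehat W$ is upper semicontinuous. Since $\#Y$ is bounded, $\widehat W$ attains its maximum over all configurations. From now on $(Y,q)$ is a maximizer and $\zeta$ is a corresponding minimizer.

A \emph{neighbor} of $Y$ is a configuration obtained by removing one point, or by adding one point with charge $1$. For each neighbor $Y'$ choose a minimizer $\zeta'$, and let $t$ be the supremum of $\|\zeta'-\zeta\|_\infty$ over all neighbors. For the moment we know only that $t\le2T$. We have
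\[
W(Y',\zeta')\le W(Y,\zeta)\le W(Y,\zeta').
\]
Lemmas \ref{lem:insert} and \ref{lem:vary} turn this into the two inequalities
\begin{align}
\psi(X(y,\zeta(y)))&\le b_1+C_Ns(y)+Ct+o(1)\quad\text{if }y\in\Sigma,\ \operatorname{dist}(y,Y)\ge D,\label{eq:add}\\
\gamma(q_i)&\le2q_i(\psi_i(x_i)-b_1)+C_Ns(y_i)+Ct+o(1).\label{eq:remove}
\end{align}

We compare $\psi$ with a version of $|v|$ whose crease follows $\zeta$. Let $h_+$ be harmonic in $\set{v>-2T}$ and $h_-$ harmonic in $\set{v<2T}$, with $h_\pm=0$ on $\partial\Omega$ and $h_\pm(X(y,\mp2T))=\zeta(y)$. Then $|h_\pm|\le T$. The boundary H\"older estimate, applied in the unscaled domains, gives
\begin{equation}\label{eq:hpm}
|h_\pm(x)-\zeta(y)|\le C_\beta\,m(|x-y|+T),\qquad y\in\Sigma .
\end{equation}
Put
\[
V=\max(v-h_+,\ h_--v),\qquad w=\psi-V,
\]
where a function is left out of the maximum wherever it is undefined. Then $V=v-h_+$ on $\set{v\ge T}$ and $V=h_--v$ on $\set{v\le-T}$. The function $V$ is subharmonic, equals $|v|$ on $\partial\Omega$, and is harmonic off the \emph{crease} $\set{2v=h_++h_-}$. By \eqref{eq:hpm},
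\begin{equation}\label{eq:V}
\big|V(x)-|v(x)-\zeta(y)|\big|\le\min\big\{2T,\ C_\beta\,m(|x-y|+T)\big\},\qquad y\in\Sigma .
\end{equation}
Each $h_\pm$ enters only at distance at least $cT$ from $\set{v=\mp2T}$. So \eqref{eq:hpm} and the interior gradient estimate give $|\nabla V|\le|\nabla v|+o(1)$ within distance $5c_0L$ of $\Sigma$. In particular, $|\nabla V|\le2a$ on $\set{|v|\le2T}$.

\begin{lemma}\label{lem:frost}
If $D$ is large and $a$ is small in terms of $\ell$, then for every $i$
\begin{equation}\label{eq:sep}
\gamma(q_i)+c_N\sum_{0<d_{ij}\le\ell}d_{ij}^{2-N}\le\frac{C_N}\ell+Ct+o(1).
\end{equation}
Moreover, the following are bounded by $C(1+t)$: $|\psi_i|+|\nabla\psi_i|$ in $B_2(x_i)$; $|w|$ outside $\bigcup_iB_1(x_i)$; and the average of $|w|$ over any ball of radius at least $1$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:supw}
\sup w\le b_1+C_N/\ell+Ct+o(1).
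\end{equation}
We may assume that $\sup w>0$. The function $w$ is upper semicontinuous, vanishes on $\partial\Omega$, and is subharmonic off the crease. So its maximum is attained at a point $x^*$ of the crease. By \eqref{eq:hpm}, $x^*=X(y,z)$ with $|z-\zeta(y)|\le C_\beta m(T)$, and $V(x^*)=o(1)$. Jensen's formula and the maximality of $w(x^*)$ give
\[
\sum_jq_j\big(\Gamma(x^*-x_j)-\Gamma(4\ell)\big)_+=\fint_{\partial B_{4\ell}(x^*)}\psi\,dS-\psi(x^*)\le8a\ell .
\]
Choose $a$ so that $8a\ell<\frac12(\Gamma(2\ell)-\Gamma(4\ell))$. Then no $x_j$ lies in $B_{2\ell}(x^*)$. Hence $\operatorname{dist}(y,Y)\ge\ell$, so \eqref{eq:add} applies, with $s(y)\le C_N/\ell+o(1)$. Since $|\nabla\psi|\le C\log L$ in $B_1(x^*)$ and $m(T)\log L\to0$, we obtain \eqref{eq:supw}.

Now apply Jensen's formula at $x_i$. Since $V(x_i)=o(1)$,
\[
\psi_i(x_i)+\sum_{j\ne i}q_j\big(\Gamma(r_{ij})-\Gamma(4\ell)\big)_+-q_i\Gamma(4\ell)=\fint_{\partial B_{4\ell}(x_i)}\psi\,dS\le\sup w+8a\ell+o(1).
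\]
Both $\Gamma(4\ell)$ and $a\ell$ are at most $C_N/\ell$. Therefore
\[
\psi_i(x_i)-b_1\le\frac{C_N}\ell+Ct+o(1)-c_N\sum_{0<d_{ij}\le\ell}d_{ij}^{2-N}.
\]
On the other hand,
\[
s(y_i)\le D^{-2}\sum_{0<d_{ij}\le\ell}d_{ij}^{2-N}+\frac{C_N}\ell+o(1).
\]
Substituting both bounds in \eqref{eq:remove} gives \eqref{eq:sep} if $D$ is large.

The harmonic function $\psi_i$ is at most $C(1+t)$ on $\partial B_3(x_i)$ by \eqref{eq:supw}, and at least $-C(1+t)$ at $x_i$ by \eqref{eq:remove}. Harnack's inequality gives the bound in $B_2(x_i)$. In particular, $w\ge-C(1+t)$ on the spheres $\partial B_1(x_i)$. The function $w$ is superharmonic outside these spheres, so the same lower bound holds there. The bound on averages follows because $\Gamma$ is integrable on $B_1$.
\end{proof}

\begin{lemma}\label{lem:equi}
We have $\mu_L\to\mu$ weakly. If $y\in\Sigma$ and $C(1+t)\le\rho\le c_0L$, then $B_\rho(y)$ contains at least $c\rho^{N-1}$ points of $Y$.
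\end{lemma}

\begin{proof}
We have $\Delta\psi=\omega\sum q_j\delta_{x_j}$ and $\Delta|v_1|=\omega\mu$. By Lemma \ref{lem:frost} and \eqref{eq:V}, the average of $|\psi-|v||$ over $\Omega$ is $O(T)=o(L)$. Since $|x_j-y_j|\le CT$, the first statement follows.

For the second, let $\phi$ be a standard bump function supported in the ball of radius $\rho/4$ about $X(y,\zeta(y))$. By Lemma \ref{lem:frost} and \eqref{eq:V},
\[
\omega\sum_jq_j\phi(x_j)\ge\int|v-\zeta(y)|\,\Delta\phi\,dx-C\rho^{N-2}\big(1+t+C_\beta m(\rho+T)\big).
\]
The integral equals $2\int_{\set{v=\zeta(y)}}\phi\,|\nabla v|\,dS\ge c\rho^{N-1}$, and $m(\rho+T)=o(1)\rho$. We conclude by \eqref{eq:dist}.
\end{proof}

Thus Proposition \ref{prop:convex} applies to $Y$. It allows us to improve the bound on $t$.

\begin{lemma}\label{lem:t}
For large $L$ we have $t\le1/T$.
\end{lemma}

\begin{proof}
Let $Y'$ be a neighbor. By Lemmas \ref{lem:insert}, \ref{lem:vary} and \ref{lem:frost}, $|W(Y',\cdot)-W(Y,\cdot)|\le CT$ on all of $Z$. Since $\zeta'$ minimizes $W(Y',\cdot)$, it follows that $W(Y,\zeta')\le W(Y,\zeta)+CT$. Since $\zeta$ minimizes $W(Y,\cdot)$ on the convex set $Z$, Proposition \ref{prop:convex} gives
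\[
\sum_i(\zeta'(y_i)-\zeta(y_i))^2\le C_\beta TL .
\]
Suppose that $|\zeta'-\zeta|>1/T$ at some point. Then $|\zeta'-\zeta|\ge1/(2T)$ on a ball of radius $\rho=L(\log L)^{-C_\beta}$. By Lemma \ref{lem:equi}, the sum is at least $cT^{-2}\rho^{N-1}$. This is impossible for large $L$, because $N-1\ge2$.
\end{proof}

We now fix $\ell=\ell(N)$ so large that \eqref{eq:sep}, with $t=o(1)$, implies
\begin{equation}\label{eq:interior}
|q_i-1|<\delta,\qquad d_{ij}>D\quad(i\ne j).
\end{equation}
This determines $a(N)$. From now on we may replace $1+t$ by $2$ in Lemmas \ref{lem:frost} and \ref{lem:equi}. The resulting constants do not depend on $\beta$.

\section{The constraints on the heights are inactive}\label{sec:heights}

Define the normal force on the $i$th hole by
\[
F_i=\frac{\partial_{z_i}W}{2q_i|n(x_i)|^2}=\nabla v(x_i)\cdot\nabla\psi_i(x_i)+\frac1{2q_i}\nabla v(x_i)\cdot\nabla_{x_i}R .
\]
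We will show that $F$ behaves like a nonlocal operator of order one applied to $z$. The term coming from $R$ is controlled by reflection symmetry.

\begin{lemma}\label{lem:odd}
We have
\[
|\nabla v(x_i)\cdot\nabla_{x_i}R|\le C_N\sum_{j\ne i}|z_i-z_j|\,d_{ij}^{-N-1}+C\frac{\log L}L .
\]
\end{lemma}

\begin{proof}
Fix $i$. Let $e=\nabla v(x_i)/|\nabla v(x_i)|$, and let $\varrho$ be the reflection across $e^\perp$. Put
\[
\alpha_j=e\cdot(x_j-x_i),\qquad o_j=\|p_j-\varrho p_j\| .
\]
Use the weights $\theta_{jl}=d_{jl}^{-N-1}$ for $j\ne l$ and $\theta_{jj}=1/D$.

By Lemma \ref{lem:one} (c), $o_j\le C_N\|g_j-\varrho g_j\|$. Reflecting the source $\sigma_l$ across the plane $x_j+e^\perp$ moves it by $2|\alpha_j-\alpha_l|$ and replaces $p_l$ by $\varrho p_l$. This changes its contribution to $g_j$ by at most $C_N(|\alpha_j-\alpha_l|+o_l)\theta_{jl}$. Indeed, we may use the mean value theorem if $|\alpha_j-\alpha_l|\le d_{jl}/2$, and the trivial bound $C_Nd_{jl}^{-N}$ otherwise. The terms involving $h$ and $H$ contribute $O(1/L)$. Hence
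\[
o_j\le C_N\sum_{l\ne j}\theta_{jl}\big(|\alpha_j|+|\alpha_l|+o_l\big)+C/L .
\]
We have $\sum_l\theta_{jl}\le C_N/D$. Since $\max(d_{ij},d_{jl})\ge d_{il}/2$, we also have $\sum_{j\ne l}\theta_{ij}\theta_{jl}\le C_N\theta_{il}/D$. Multiply the last inequality by $\theta_{ij}$ and sum over all $j$. For large $D$ we get
\begin{equation}\label{eq:o}
\sum_j\theta_{ij}o_j\le\sum_j\theta_{ij}|\alpha_j|+C/L .
\end{equation}

With $p$ frozen, $\nabla_{x_i}R=-2\sum_{j\ne i}\nabla I_j(x_i-x_j)+O(L^{-2})$. Here $I_j$ is the interaction $\ip{\sigma_i\otimes\sigma_j}\Gamma$ minus its point charge part, regarded as a function of $x_i-x_j$. It satisfies $|D^kI_j(r)|\le C_N|r|^{-N-k}$. If $p_i$ and $p_j$ are replaced by their even parts, then $I_j$ becomes even under $\varrho$, and its derivative in the direction $e$ is at most $C_N|\alpha_j|d_{ij}^{-N-2}$. The odd parts contribute at most $C_N(o_i+o_j)d_{ij}^{-N-1}$. By \eqref{eq:o},
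\[
|e\cdot\nabla_{x_i}R|\le C_N\sum_{j\ne i}|\alpha_j|\,d_{ij}^{-N-1}+C/L .
\]
Finally, $|\nabla v(x_i)|\,|\alpha_j|\le|z_i-z_j|+Cd_{ij}^2/L$.
\end{proof}

Let $\chi$ be a smooth, radially nonincreasing function supported in $B_1$ with integral one, and let $\chi_M=M^{-N}\chi(\cdot/M)$. By Newton's theorem,
\[
\nabla(\Gamma-\Gamma*\chi_M)(x)=-\kappa_M(|x|)\,x,\qquad\kappa_M(r)=r^{-N}\int_{|x|>r/M}\chi\,dx .
\]
The kernel $\kappa_M$ is nonnegative, vanishes for $r\ge M$, and satisfies $0\le r^{-N}-\kappa_M(r)\le C_NM^{-N}$. For $1\le M\le c_0L$ we obtain
\begin{equation}\label{eq:local}
\nabla\psi_i(x_i)=\nabla(\psi*\chi_M)(x_i)+\sum_{j\ne i}q_j\kappa_M(r_{ij})(x_i-x_j).
\end{equation}
Since $\psi=V+w$ and $|\nabla V|\le C$, Lemma \ref{lem:frost} bounds both gradients. Thus
\begin{equation}\label{eq:drift}
\Big|\sum_{j\ne i}q_j\kappa_M(r_{ij})(x_i-x_j)\Big|\le C,\qquad1\le M\le c_0L .
\end{equation}

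\begin{lemma}\label{lem:force}
Let $LT^{-1/2}\le M\le c_0L$ and $\vartheta=V-|v-z_i|$. Then
\[
F_i=\sum_{j\ne i}q_j\kappa_M(r_{ij})(z_i-z_j)+\nabla v(x_i)\cdot\nabla(\vartheta*\chi_M)(x_i)+\mathrm{Err},
\]
where
\[
|\mathrm{Err}|\le C_N\sum_{j\ne i}\kappa_M(r_{ij})\frac{|z_i-z_j|}{d_{ij}}+\frac CM+\frac CL\Big(\log L+\min\set{T\log L,\ C_\beta m(M)}\Big).
\]
\end{lemma}

\begin{proof}
The bound in Lemma \ref{lem:odd} can be included in $\mathrm{Err}$. Indeed, $\kappa_M(r)\ge r^{-N}/2$ for $r\le c_NM$, and the more distant points contribute $O(TM^{-2})$.

Let $P(x)=v(x)-z_i-\nabla v(x_i)\cdot(x-x_i)$, so that
\[
\nabla v(x_i)\cdot(x_i-x)=z_i-v(x)+P(x).
\]
Let $k(x)$ be $\kappa_M(|x-x_i|)P(x)$ times a smooth cutoff that vanishes on $B_1(x_i)$ and equals $1$ outside $B_2(x_i)$. Then $|\Delta k|\le C|x-x_i|^{-N}/L$. Define the linear functional
\[
\Lambda(f)=\nabla v(x_i)\cdot\nabla(f*\chi_M)(x_i)+\frac1\omega\int f\,\Delta k\,dx .
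\]
By \eqref{eq:local},
\[
\nabla v(x_i)\cdot\nabla\psi_i(x_i)=\sum_{j\ne i}q_j\kappa_M(r_{ij})(z_i-z_j)+\Lambda(\psi).
\]

We make the same computation for $f=|v-z_i|$, starting from
\[
f=f*\chi_M-\omega^{-1}(\Gamma-\Gamma*\chi_M)*\Delta f .
\]
Differentiate in the direction $\nabla v(x_i)$, and average the two one-sided limits at $x_i$. The left side gives $0$. The measure $\Delta f$ is a single layer on $\set{v=z_i}$, so the jump relations give
\[
0=\nabla v(x_i)\cdot\nabla(f*\chi_M)(x_i)+\frac1\omega\int\kappa_M(|x-x_i|)\,P\,d(\Delta f).
\]
The cutoff changes the last integral by $O(1/L)$. Hence $\Lambda(f)=O(1/L)$, and
\[
\Lambda(\psi)=\Lambda(w)+\Lambda(\vartheta)+O(1/L).
\]
Summing over dyadic annuli, Lemma \ref{lem:frost} gives $|\Lambda(w)|\le C/M+C(\log L)/L$. Likewise, \eqref{eq:V} gives $\int|\vartheta\,\Delta k|\,dx\le CL^{-1}\min\set{T\log L,\ C_\beta m(M)}$.
\end{proof}

\begin{lemma}\label{lem:box}
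If $z_i=T$, then $F_i>0$. If $z_i=-T$, then $F_i<0$.
\end{lemma}

\begin{proof}
Replacing $v$ by $-v$ if necessary, we may assume $z_i=T$. Take $M=LT^{-1/2}$, so that $m(M)=T^{1-\beta/6}$. All the differences $z_i-z_j$ are nonnegative. For large $D$, the first sum in Lemma \ref{lem:force} therefore dominates the sum in $\mathrm{Err}$. The rest of $\mathrm{Err}$ is $o(T/L)$.

Let $k_M(x)=-\chi_M'(r)/r\ge0$, where $r=|x-x_i|$. Then
\[
\nabla v(x_i)\cdot\nabla(\vartheta*\chi_M)(x_i)=\int\vartheta\,(v-T-P)\,k_M\,dx .
\]
Since $|P|\le CM^2/L$ on $B_M(x_i)$, the term containing $P$ is at most $C_\beta m(M)/L=o(T/L)$. The layer $\set{|v|<T}$ contributes $O(T^3M^{-3})$. On $\set{v\le-T}$ we have $\vartheta=h_--T\le0$, so $\vartheta\,(v-T)\ge0$. On $\set{v\ge T}$ we have $\vartheta=T-h_+$. The maximum principle in $\set{v>-2T}$ gives $T-h_+\ge cT(v+2T)/L$. So this last region contributes at least
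\[
\frac{cT}L\int_{\set{v>T}}(v-T)^2k_M\,dx\ge\frac{c'T}L ,
\]
with $c'>0$ independent of $L$. Hence $F_i>0$ for large $L$.
\end{proof}

\begin{lemma}\label{lem:pair}
If $\beta$ is small enough, $i\ne j$, and $z_i-z_j=m(d_{ij})$, then $F_i>F_j$.
\end{lemma}

\begin{proof}
Put $\rho=d_{ij}$. Since $m(\rho)\le2T$, we have $\rho=o(L)$. Take $M=c_0L$, and write $\kappa_l=\kappa_M(r_{il})$. Since $|\vartheta|\le2T$, Lemma \ref{lem:force} gives
\begin{equation}\label{eq:Fi}
F_i\ge\sum_{l\ne i}\kappa_l\Big(q_l(z_i-z_l)-C_N\frac{|z_i-z_l|}{d_{il}}\Big)-C\frac{T\log L}L .
\end{equation}
For every $l$ we have $z_i-z_l\ge m(\rho)-m(d_{jl})$. Define
\[
\varphi_l=\begin{cases}m(\rho)-m(d_{jl}),&d_{il}\le\rho/2,\\ \min\set{0,\ m(\rho)-m(d_{jl})},&d_{il}>\rho/2.\end{cases}
\]
Then $z_i-z_l-\varphi_l\ge0$. For $d_{il}>\rho/2$ this quantity is at least $(z_i-z_l)_+$. Using $s^\beta-1\le2\beta s^{1/2}$ for $s\ge1$, we find
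\begin{equation}\label{eq:phi}
|\varphi_l|\le C\beta\,m(\rho)\min\big\{d_{il}/\rho,\ (d_{il}/\rho)^{1/2}\big\}.
\end{equation}

We claim that
\begin{equation}\label{eq:barrier}
\Big|\sum_{l\ne i}q_l\kappa_l\varphi_l\Big|+\sum_{l\ne i}\kappa_l\frac{|\varphi_l|}{d_{il}}\le C\beta\,\frac{m(\rho)}\rho .
\end{equation}
The second sum, and the part of the first with $d_{il}>\rho/2$, are bounded directly by \eqref{eq:phi}. For $d_{il}\le\rho/2$, Taylor's formula gives
\[
\varphi_l=-\beta\frac{m(\rho)}\rho\,\frac{y_i-y_j}\rho\cdot(y_l-y_i)+O\big(\beta\,m(\rho)\,d_{il}^2/\rho^2\big).
\]
The quadratic terms sum to $O(\beta m(\rho)/\rho)$. So it suffices to bound $\sum_{d_{il}\le\rho/2}q_l\kappa_l(y_l-y_i)$ by $C$. Replacing $y_l-y_i$ by $x_l-x_i$ costs $o(1)$, by \eqref{eq:dist} and \eqref{eq:sums}. Replacing $\kappa_M$ by $\kappa_{\rho/4}$ costs $O(1)$, because the two kernels differ by $O(\rho^{-N})$. What remains is bounded by \eqref{eq:drift}. This proves \eqref{eq:barrier}.

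In \eqref{eq:Fi}, write $z_i-z_l$ as the sum of $\varphi_l$ and a nonnegative number. For large $D$ we have $q_l-C_N/d_{il}\ge1/4$. Hence
\[
F_i\ge c\rho^{-N}\sum_{\rho/2<d_{il}\le5\rho}(z_i-z_l)_+-C\beta\frac{m(\rho)}\rho-C\frac{T\log L}L .
\]
By symmetry, the same bound holds for $-F_j$, with the sum of $(z_l-z_j)_+$ over $\rho/2<d_{jl}\le5\rho$.

The two sums together are at least $c\rho^{N-1}m(\rho)$. If $\rho\le C$, the term $l=j$ in the first sum suffices. Otherwise, apply Lemma \ref{lem:equi} to a ball of radius $\rho$ centered on $\Sigma$ at distance $3\rho$ from $y_i$. It contains $c\rho^{N-1}$ points that occur in both sums, and each of them satisfies $(z_i-z_l)_++(z_l-z_j)_+\ge m(\rho)$. Therefore
\[
F_i-F_j\ge(c-C\beta)\frac{m(\rho)}\rho-C\frac{T\log L}L ,
\]
with $c$ and $C$ independent of $\beta$. Fix $\beta$ so that $C\beta\le c/2$. Since $m(\rho)/\rho\ge T(\log L)^{4/3}/L$, the right side is positive for large $L$.
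\end{proof}

\begin{proposition}\label{prop:inactive}
For large $L$, the vector $z$ lies in the interior of $Z(Y)$, and $\nabla_zW=0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:box} and \ref{lem:pair}, $z-\tau F\in Z(Y)$ for small $\tau>0$. Since $z$ is a minimizer,
\[
0\le-\sum_iF_i\,\partial_{z_i}W=-2\sum_iq_i|n(x_i)|^2F_i^2 .
\]
So $F=0$. The same two lemmas now show that no constraint is active.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a large $L$. By Proposition \ref{prop:convex} and continuity, $W(Y',q',\cdot)$ has positive definite Hessian on $Z(Y')$ for all $(Y',q')$ near $(Y,q)$. By Proposition \ref{prop:inactive} and the implicit function theorem, it has an interior critical point depending smoothly on $(Y',q')$, and this point is its minimizer. Thus $\widehat W$ is smooth near $(Y,q)$, and its gradient there is $\nabla_{Y,q}W$. By \eqref{eq:interior} the maximum is interior, so this gradient vanishes. Since $X$ is a local diffeomorphism, $\nabla_{x,q}W=0$.

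Let $u$ be the solution given by Lemma \ref{lem:crit}, and put $u_\eps=\eps u(\cdot/\eps)$. Part (a) follows from Lemmas \ref{lem:one} and \ref{lem:equi}. The test functions of Lemma \ref{lem:one} (d), translated to the points $x_i$, have disjoint supports. This proves (b).

By \eqref{eq:u}, $|u-\psi|\le C$ outside the balls $B_4(x_i)$, and $u\le C$ inside them. So Lemma \ref{lem:frost} and \eqref{eq:V} give $|u-|v||\le CT$, that is,
\[
\big|u_\eps-|v_1|\big|\le C\eps|\log\eps|^{4/\beta}.
\]
Hence the positive measures $\Delta u_\eps=dS|_{F(u_\eps)}$ converge weakly to $\Delta|v_1|=2|\nabla v_1|\,dS|_{\Sigma_1}$. The free boundaries lie within $C\eps T$ of $\Sigma_1$, so they converge to $\Sigma_1$ in Hausdorff distance. Near $\partial\Omega_1$ the convergence of $u_\eps$ is smooth. Therefore
\[
\int_{\Omega_1}|\nabla u_\eps|^2dx=\int_{\partial\Omega_1}|v_1|\,\partial_\nu u_\eps\,dS\to\int_{\Omega_1}|\nabla v_1|^2dx,
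\]
which gives convergence in $H^1$.
\end{proof}

We now return to the notation of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Split $\partial\Omega$ into two nonempty unions of components, $\partial_+$ and $\partial_-$. Let $v$ be harmonic with $v=\pm u_0$ on $\partial_\pm$. Its nodal set $\Sigma$ is nonempty and compact. If $0$ is a regular value of $v$, then Theorem \ref{thm:main} applies for all $\lambda\ge a^{-1}\max_\Sigma|\nabla v|$. This condition is open in $u_0$ and in $\Omega$. It is dense in $u_0$ by Sard's theorem, because replacing $u_0$ by $u_0\pm\tau$ on $\partial_\pm$ replaces $v$ by $v+\tau$.

Let $u_0\equiv1$. By Hopf's lemma, $\set{v<1-\tau}$ is a smooth domain that tends to $\Omega$ as $\tau\searrow0$. The corresponding harmonic function is $(v+\tau/2)/(1-\tau/2)$, and it has $0$ as a regular value for almost every $\tau$. For a ring that is star-shaped about the origin, let $\partial_+$ be the outer boundary. The harmonic function $x\cdot\nabla v$ is nonnegative on $\partial\Omega$ and not identically zero, so it is positive in $\Omega$.
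\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $\lambda=1$. Adding a small constant to $v$, we may assume by Sard's theorem that $0<|\nabla v|<a$ on $\set{v=0}\cap\bar B_{1+3r}$ for some $r>0$. Extend $v$ from this ball to a smooth function $f$ on $\R^N$ that is a positive constant near infinity and has $0$ as a regular value. Multiply $f$ by a positive function, at most $1$, that equals $1$ on $B_{1+2r}$ and is small outside $B_{1+3r}$. Then $0<|\nabla f|<a$ on $\set{f=0}$. Finally, subtract $f^2\Delta f/(2|\nabla f|^2)$ times a cutoff that equals $1$ near $\set{f=0}$ and is supported close to this set. This does not change the zero set, the gradient on it, or the values in $B_{1+2r}$. It makes $\Delta f=0$ on $\set{f=0}$.

For small $s>0$ choose a smooth open set $\Omega$ with
\[
\bar B_1\cup\set{|f|\le s}\subset\Omega\subset B_{1+r}\cup\set{|f|<2s}.
\]
Let $\tilde v$ be harmonic in $\Omega$ with boundary values $f$. In $\Omega$, the function $\Delta f$ is $O(s)$ and is supported in the layer $\set{|f|<2s}$. Comparison with its Newtonian potential gives $|\tilde v-f|\le Cs^2$. Interior estimates on balls of radius $cs$ then give $|\nabla(\tilde v-f)|\le Cs$ on $\set{|f|\le s/2}$. Thus $\tilde v\ne0$ on $\partial\Omega$, and $0<|\nabla\tilde v|<a$ on $\set{\tilde v=0}$.

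Consider the component of $\Omega$ that contains $\bar B_1$. If $\tilde v$ has no zeros there, then $|\tilde v|$ is itself a classical solution. Otherwise it is a uniform limit of classical solutions by Theorem \ref{thm:main}. Now let $s\to0$.
\end{proof}

\section{Appendix: the second variation in the continuum}\label{sec:app}

We prove the positivity of the form $Q$ of \eqref{eq:Q} by Thomson's principle. We work in the unscaled domain and omit the subscript $1$.

\begin{lemma}\label{lem:Q}
We have $Q(\xi)>0$ for every nonzero $\xi\in H^{1/2}(\Sigma)$.
\end{lemma}

\begin{proof}
First let $\xi$ be smooth, and let $\mu_\tau$ be the image of $\mu$ under $y\mapsto y_\tau$. Let $s_\tau$ be the sign of $v$, modified near $\Sigma$ so that $s_\tau(X(y,z))$ is the sign of $z-\tau\xi(y)$. The flux of $\nabla v$ is constant along its flow tubes, so $\divg(s_\tau\nabla v)=\omega\mu_\tau$.

Let $j$ be any bounded vector field, smooth near $\partial\Omega$, with $\divg j=\omega\mu_\tau$. The field $j-\nabla h+\nabla G\mu_\tau$ is divergence free, hence orthogonal to $\nabla G\mu_\tau$. Therefore
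\[
\omega\iint G\,d\mu_\tau\,d\mu_\tau=\int|\nabla G\mu_\tau|^2dx\le\int|j-\nabla h|^2dx .
\]
Also $\omega\int h\,d\mu_\tau=\int_{\partial\Omega}|v|\,j\cdot\nu\,dS-\int\nabla h\cdot j\,dx$. It follows that
\[
\omega\mathcal E(\tau)\ge2\int_{\partial\Omega}|v|\,j\cdot\nu\,dS-\int|j|^2dx-\int|\nabla h|^2dx ,
\]
with equality for $\tau=0$ and $j=\nabla|v|$.

On $\Sigma$ let $\nu=\nabla v/|\nabla v|$. Given $\phi\in C^\infty(\Sigma)$, let $\theta$ be harmonic in $\Omega\setminus\Sigma$, with $\theta=0$ on $\partial\Omega$ and $\partial_\nu\theta=\phi$ from both sides of $\Sigma$. Such a function exists because, by the maximum principle for $v$, every component of $\Omega\setminus\Sigma$ meets $\partial\Omega$ in its closure. The field $k$ equal to $\nabla\theta$ on $\Omega\setminus\Sigma$ is divergence free in $\Omega$, so $\int_{\partial\Omega}|v|\,k\cdot\nu\,dS=\int s_0\nabla v\cdot k\,dx$. Taking $j=s_\tau\nabla v+\tau k$, we obtain
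\begin{align*}
\omega\big(\mathcal E(\tau)-\mathcal E(0)\big)&\ge2\tau\int(s_0-s_\tau)\nabla v\cdot k\,dx-\tau^2\int|k|^2dx\\
&=\tau^2\Big(4\int_\Sigma\xi\phi\,dS-\int|k|^2dx\Big)+o(\tau^2).
\end{align*}
This holds for both signs of $\tau$. Hence $\mathcal E'(0)=0$ and
\[
\frac\omega2\,Q(\xi)\ge4\int_\Sigma\xi\phi\,dS-\int|k|^2dx .
\]
By density, the inequality holds for all $\xi\in H^{1/2}$. If $\xi\ne0$, choose $\phi$ with $\int_\Sigma\xi\phi\,dS>0$ and multiply it by a small positive number. The right side is then positive.
\end{proof}

\end{document}
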